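\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\Pj}{\mathbb P}\newcommand{\Hh}{\mathbb H}
\newcommand{\OO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\Db}{\mathrm D^{\mathrm b}}
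\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ku}{Ku}\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\exc}{exc}

\title[Stability conditions on Fano manifolds of index one]{Stability conditions on Kuznetsov components\\ of Fano manifolds of index one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Kuznetsov component of every complex Fano manifold of index one, in any dimension, carries a Bridgeland stability condition. More generally, for every smooth complex projective variety, the quotient of the derived category by the numerically flat bundles carries a stability condition with the support property. It is the endpoint of an explicit path of stability conditions that starts at large volume. On a simply connected Calabi--Yau manifold this endpoint is a conifold point: the structure sheaf becomes massless there, and no other stable object does. The main ingredient is an inequality of Bogomolov--Gieseker type for Chern characters of all degrees, in which the rank does not appear.
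\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge2$. If $X$ is Fano, its structure sheaf is exceptional, and
\[
 \Db(X)=\langle\OO_X^\perp,\OO_X\rangle,\qquad \OO_X^\perp=\{E:H^\bullet(X,E)=0\}.
\]
When $X$ has index one, $\OO_X^\perp$ is the \emph{Kuznetsov component} $\Ku(X)$. If $X$ is a strict Calabi--Yau manifold, $\OO_X$ is spherical, and mirror symmetry predicts a \emph{conifold point} on the boundary of the stability manifold, where the mass of $\OO_X$ vanishes. In both cases one wants a stability condition on the Verdier quotient $\Db(X)/\langle\OO_X\rangle$. A numerical central charge cannot distinguish $\OO_X^{\oplus r}$ from other flat bundles, so for general $X$ these must be removed as well.

\begin{definition}
A vector bundle is \emph{numerically flat} if it is an iterated extension of unitary flat bundles~\cite[Theorem~1.18]{DPS}. Let $\Flat(X)\subset\Db(X)$ be the thick subcategory that these bundles generate.
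\end{definition}

Fix a very ample divisor $H$. Put $v_j(E)=H^{n-j}\ch_j(E)$ and
\[
 v=(v_0,v_1,\ldots,v_n),\qquad w=(v_1,\ldots,v_n),\qquad
 P_E(y)=\sum_{j=0}^n\frac{n!}{(n-j)!}\,v_j(E)\,y^j .
\]
For $z=-1/y$ we have $P_E(y)=n!\,y^n\int_Xe^{-zH}\ch(E)$. So for small $y$ in the upper half-plane, $P_E(y)$ is a multiple of the usual large-volume central charge.

\begin{theorem}\label{thm:main}
There is an integer $\kappa>0$, depending only on $n$, with the following property. For a sufficiently small rational number $u>0$, put
\[
 y=u(-\kappa+\ii),\qquad Z(E)=P_E(y),\qquad B(E)=-u\Im P_E'(y).
\]
\begin{enumerate}
\item[(a)] There is a stability condition $\sigma=(Z,\cP)$ on $\Db(X)$, with the support property for $v$, for which skyscraper sheaves are semistable.
\item[(b)] There are constants $c,K>0$ such that every $\sigma$-semistable object $E$ of phase in $[-\frac12,\frac12]$ satisfies
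\begin{equation}\label{eq:main}
 c\,\|w(E)\|\le B(E)+K\,|\Im Z(E)|.
\end{equation}
\item[(c)] The objects of $\cP(0)$ with $w=0$ are exactly the numerically flat bundles.
\item[(d)] Let $\cA=\cP((0,1])$ and $Z_s=s\Re Z+(1-s)B+\ii\Im Z$. The pairs $\sigma_s=(Z_s,\cA)$, $0<s\le1$, form a continuous path of stability conditions on $\Db(X)$. The charge $Z_0$ and the image of $\cA$ form a stability condition on $\Db(X)/\Flat(X)$, with the support property for $w$.
\end{enumerate}
\end{theorem}

Neither side of \eqref{eq:main} involves the rank. For $n=2$ one has $B=-4u^2\ch_2$, and \eqref{eq:main} is a form of Bogomolov's inequality.

\begin{corollary}\label{cor:fano}
Suppose that $X$ is simply connected and $H^j(X,\OO_X)=0$ for $j>0$, as holds for every Fano manifold. Then $\OO_X^\perp$ admits a numerical stability condition with the support property. In particular, $\Ku(X)$ admits one for every Fano manifold $X$ of index one.
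\end{corollary}

\begin{corollary}\label{cor:conifold}
Suppose that $X$ is simply connected. Then $\OO_X$ is $\sigma_s$-stable for all $0<s\le1$, and its mass tends to zero with $s$. The masses of all $\sigma_s$-stable objects other than shifts of $\OO_X$ are bounded below by a positive constant independent of $s$.
\end{corollary}

Li proved that $\Db(X)$ always has stability conditions~\cite{Li}. The problem for semiorthogonal components is raised in the introduction of~\cite{LLL}, and it is closely tied to the noncommutative minimal model program~\cite{HL,KRZ}. The known constructions on Kuznetsov components use the geometry of a particular family. They cover Fano threefolds of Picard rank one and cubic fourfolds~\cite{BLMS}, Gushel--Mukai varieties~\cite{PPZ}, cubic fivefolds~\cite{PLiu}, and Fano hypersurfaces of degrees $3$, $4$ and $6$~\cite{Wu}. Aravena, Liu and Tevelev recently treated all smooth hypersurfaces by means of matrix factorizations~\cite{ALT}. Their theorem is our starting point. Corollary~\ref{cor:fano} needs no equations and no classification.

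Massless objects, and the stability conditions that they induce on quotients, were studied in general by Broomhead, Pauksztello, Ploog and Woolf~\cite{BPPW}. Toda studied curve counting around the conifold point of a Calabi--Yau threefold~\cite{Toda}. Inequalities for $\ch_3$ of tilt-semistable objects were proposed in~\cite{BMT}. The results closest to \eqref{eq:main} that we know are the large-volume tilt inequality on threefolds in~\cite{OAIvolume} and the work of Li, Liu, Perry and Zhao~\cite{LLPZ}, who apply Frobenius pullback to tilt-semistable objects. Part~(c) extends Simpson's theorem on semistable sheaves~\cite[Theorem~2]{Simpson}, which we use, to complexes, at a volume that does not depend on the rank.

For Fano manifolds of index at least two, we treat $\OO_X^\perp$ but not the smaller category $\Ku(X)$. In contrast with~\cite{ALT}, we do not claim Gepner symmetry, a mass--Hom bound, or support on the full numerical lattice. We also do not identify $Z_0$ with a period of a mirror family.

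The proof is organized as follows. Section~\ref{sec:concavity} takes place on a power of an elliptic curve, in any characteristic. There the stability conditions of~\cite{YLiu} depend on $n$ complex parameters, and we show that the mass of any object is a \emph{concave} function of each parameter in suitable coordinates. A nonnegative concave function that is small at one point is small on compact sets. This gives a version of \eqref{eq:main} for objects that are only \emph{nearly} semistable, with an error term measured by classical slopes.

Section~\ref{sec:projection} constructs $\sigma$ from a finite map $X\to\Pj^n$. Pushforward along this map preserves phases only approximately, and it changes slopes and Chern characters by amounts proportional to the rank. The latter errors disappear if we reduce modulo $p$, pull back by Frobenius, and let $p\to\infty$. The error in the phases persists, but the estimate of Section~\ref{sec:concavity} tolerates it. Section~\ref{sec:quotient} deduces \eqref{eq:main} and passes to the quotient.

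\section{Generalities on stability conditions}\label{sec:generalities}

\subsection{Conventions}
We follow~\cite{Bridgeland}. A stability condition is always required to have the support property $\|v(E)\|\le K|Z(E)|$, for semistable $E$, with respect to a class map $v$ to a finite-rank lattice. The \emph{phases} of an object are those of its Harder--Narasimhan (HN) factors, and $\phi^\pm$ are the extreme ones. The \emph{mass} is the sum of $|Z|$ over the HN factors. It is subadditive in distinguished triangles~\cite[Proposition~3.3]{Ikeda}. A stable object remains stable under small deformations of the stability condition.

Functors are derived, $\cH^j$ denotes a cohomology sheaf, and $\Hh$ is the open upper half-plane. We write $a\lesssim b$ if $a\le Kb$ for a constant $K>0$; what $K$ may depend on is specified in each section. Slopes are normalized so that the polarization has slope $1$. For a sheaf $V$, $\mu_{\min}(V)$ is the least slope of a nonzero torsion-free quotient, or $+\infty$ if $V$ is torsion.

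\subsection{Two existence criteria}
The first criterion allows massless objects.

\begin{lemma}\label{lem:criterion}
Let $\cA$ be an abelian category, $v:K_0(\cA)\to\Lambda$ a map to a finite-rank lattice, and $Z:\Lambda\to\C$ a homomorphism with $\Im Z\ge0$ on $\cA$. Suppose that $(\cT,\cF)$ is a torsion pair, that $\Im Z>0$ on nonzero objects of $\cF$, and that for some $c,K>0$
\begin{equation}\label{eq:criterion}
 c\|v\|\le K\Im Z-\Re Z\ \text{ on }\cT,\qquad
 c\|v\|\le K\Im Z+\Re Z\ \text{ on }\cF .
\end{equation}
Then $\cN=\{E:v(E)=0\}$ is a Serre subcategory, and $Z$ is a stability function on $\cA/\cN$ with the HN property. Its semistable objects satisfy $c\|v\|\le(K+3)|Z|$.
\end{lemma}

\begin{proof}
An object with $\Im Z=0$ lies in $\cT$, and so satisfies $c\|v\|\le-\Re Z$. The same holds for its subobjects and quotients. Hence $\cN$ is a Serre subcategory and $Z$ is a stability function on $\cA/\cN$.

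Write $E_{\cT}\subset E$ and $E_{\cF}=E/E_{\cT}$ for the torsion decomposition. If $F\subset E$, then $F_{\cT}\subset E_{\cT}$ with quotient in $\cT$, so $c\|v(F_{\cT})\|\le(K\Im Z-\Re Z)(E_{\cT})$. An upper bound on $\Re Z(F)$ therefore gives one on $\Re Z(F_{\cF})$, and then \eqref{eq:criterion} bounds $v(F_{\cF})$. Subobjects in $\cA/\cN$ lift to $\cA$, so those of phase at least that of $E$ have finitely many classes. Choose one of maximal phase and then of maximal $|Z|$, and repeat in the quotient. The resulting subobjects of $E$ have distinct classes and phase at least that of $E$. So the process stops, and it gives the HN filtration.

If $E$ is semistable, comparing $E_{\cT}$ with $E$ gives $-\Re Z(E_{\cT})\le|Z(E)|$. Hence $\Re Z(E_{\cF})\le2|Z(E)|$. Now add the two inequalities \eqref{eq:criterion}.
\end{proof}

The second criterion corrects an approximate stability condition. It is a variant of Bridgeland's deformation argument~\cite[Section~7]{Bridgeland}. Nested aisles are used in a related way in~\cite[Section~3]{ALT} and~\cite{OAIquintic}.

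\begin{lemma}\label{lem:straighten}
Let $(V_a)_{a\in\R}$ be a decreasing family of aisles of bounded t-structures with $V_{a+1}=V_a[1]$, and put $\cQ(a,b]=V_a\cap V_b^\perp$. Let $Z$ factor through a class map $v$, and let $0<\epsilon\le\frac1{100}$. Suppose that, whenever $b-a\le\frac34$, every nonzero $E\in\cQ(a,b]$ has nonzero charge of phase in $(a-\epsilon,b+\epsilon)$ and satisfies $\|v(E)\|\le K|Z(E)|$, for a fixed $K$. Then there is a stability condition $(Z,\cP)$ with
\[
 \cP(\phi)\subset\cQ(\phi-3\epsilon,\phi+3\epsilon],\qquad
 \cQ(a,b]\subset\cP([a-3\epsilon,b+3\epsilon]).
\]
\end{lemma}

\begin{proof}
We work in the heart $\cB=\cQ(-\frac12,\frac12]$. For $|t|<\frac12$ it has the torsion pair $(\cQ(t,\frac12],\cQ(-\frac12,t])$. Let $\cB_+$ consist of the objects all of whose nonzero quotients have $\Im Z>0$. Let $\cB_-$ consist of those all of whose subobjects have $\Im Z\le0$. Then
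\[
 \cQ(\epsilon,\tfrac12]\subset\cB_+\subset\cQ(-\epsilon,\tfrac12],\qquad
 \cB_-\subset\cQ(-\tfrac12,\epsilon].
\]
If $0\ne E\in\cB_-$ and $\Im Z(E)=0$, then all quotients of $E$ have $\Im Z\ge0$. Hence
\begin{equation}\label{eq:real}
 E\in\cQ(-\epsilon,\epsilon]\quad\text{and}\quad Z(E)>0.
\end{equation}

Fix $E\in\cB$. Its subobjects $F$ with $\Im Z(F)\ge0$ have finitely many classes. Indeed, let $F_1\subset E_1$ be the parts of $F$ and $E$ in $\cQ(-\frac18,\frac12]$. The charges of $F_1$ and $E_1/F_1$ lie in a fixed sector of angle less than $\pi$, so $v(F_1)$ is bounded. Moreover $\|v(F/F_1)\|\lesssim-\Im Z(F/F_1)\le\Im Z(F_1)$.

Choose $F\subset E$ with $\Im Z(F)$ maximal and, subject to this, with $\Re Z(F)$ minimal. Then $E/F\in\cB_-$. Suppose that $F'\subsetneq F$ has $\Im Z(F/F')\le0$. Then $F'$ also maximizes $\Im Z$, so $F/F'\in\cB_-$, and \eqref{eq:real} contradicts the choice of $F$. Thus $F\in\cB_+$, and $(\cB_+,\cB_-)$ is a torsion pair.

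By \eqref{eq:real}, $Z$ is a stability function on the tilted heart $\cA=\langle\cB_-[1],\cB_+\rangle$. Lemma~\ref{lem:criterion} applies to the torsion pair $(\cB_-[1],\cB_+)$, with $\cN=0$. This gives $(Z,\cP)$, and $V_\epsilon\subset\cP(>0)\subset V_{-\epsilon}$.

Let $E\in\cP(\phi)$ with $0<\phi\le1$, so that $E\in\cQ(-\epsilon,1+\epsilon]$. For $\epsilon\le t\le1-\epsilon$, truncating $E$ at $V_t$ gives a short exact sequence in $\cA$. The subobject has phase greater than $t-\epsilon$, so it vanishes if $t\ge\phi+\epsilon$. The quotient has phase less than $t+\epsilon$, so it vanishes if $t\le\phi-\epsilon$. This proves the first inclusion. The second follows by orthogonality.
\end{proof}

\subsection{Powers of an elliptic curve}
Let $C$ be an elliptic curve over an algebraically closed field $k$, and put $Y=C^n$. Let $q:Y\to(\Pj^1)^n\to\Pj^n$ be the quotient by sign changes and permutations. Let $h_i$ be the pullback of $\OO(1)$ from the $i$th copy of $\Pj^1$. It has degree $2$ on the $i$th factor, and $h=\sum h_i=q^*\OO(1)$. For $z\in\Hh^n$ put
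\[
 Z_z(E)=\int_Ye^{-\sum z_ih_i}\ch(E).
\]
We identify a number $z\in\Hh$ with the diagonal point $(z,\ldots,z)$. We use the following known results.
\begin{enumerate}
\item[(F1)] For every numerical stability condition on $\Db(Y)$, the skyscraper sheaves are stable of a common phase. This phase and the central charge determine the stability condition. The HN factors of an object supported on a fiber of a projection $Y\to C$ are supported on that fiber. See \cite{FLZ} and \cite[Theorem~1.1 and Section~3]{LMPSZ}.
\item[(F2)] For $z\in\Hh\cap\Q(\ii)$ there is a stability condition $\sigma_z$ with central charge $Z_z$, for which skyscraper sheaves have phase $0$. It has the support property for the $2^n$ numbers $\int\ch(E)\prod_{i\in I}h_i$. See \cite{YLiu}, \cite[Theorem~4.5]{LMPSZ} and \cite[Section~4]{LLL}.
\item[(F3)] There is a stability condition on $\Db(\Pj^n)$ for which $G$ is semistable of phase $\phi$ exactly when $q^*G$ is $\sigma_z$-semistable of phase $\phi$. See \cite{Li} and \cite[Section~5]{LLL}.
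\item[(F4)] The conditions in (F3) form a stability condition on $\Pj^n_R$ over any finitely generated subring $R\subset\C$; see \cite[Theorem~1.1 and Part~II]{LLL}. In particular, by openness of stability~\cite[Section~20]{Families}, if $G$ is perfect on $\Pj^n_R$ and $G_{\C}$ has phases in $[a,b]$, then so do the geometric fibers of $G$ over a dense open subset of $\operatorname{Spec}R$.
\end{enumerate}

\section{Concavity of mass}\label{sec:concavity}

In this section we work on $Y$, and no constant depends on $k$ or $C$. Given $\tau\in\R$, put $y_i=1/(\tau-z_i)\in\Hh$ and
\[
 v_I(E)=2^{-n}\int_Ye^{-\tau h}\ch(E)\prod_{i\notin I}h_i,\qquad
 N_y(E)=\sum_{I\subset\{1,\ldots,n\}}v_I(E)\prod_{i\in I}y_i=2^{-n}y_1\cdots y_n\,Z_z(E).
\]
Thus $N(E)$ is a real polynomial, affine in each variable. We write $\partial_i=\partial/\partial y_i$. Let $(N_y,\cP_y)$ be the rescaling of $\sigma_z$ in which skyscraper sheaves have phase $\frac1\pi\sum\arg y_i$, and let $M_y$ be its mass. Put $\deg E=\sum_iv_{\{i\}}(E)$, so that the slope of a sheaf is $\mu=\tau+\deg/(n\rk)$. At a diagonal point $y=x+\ii u$ put
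\[
 B_y(E)=-u\sum_i\Im\partial_iN_y(E).
\]
Finally, let $\exc(E)\ge0$ be the largest degree of a subsheaf of $\cH^0(E)$.

\begin{theorem}\label{thm:model}
There are an integer $\kappa$ and constants $K$ and $0<\epsilon_0\le\frac14$, depending only on $n$, with the following property. Take $\tau=0$ and $y=u(-\kappa+\ii)$, with $u$ so small that $\Im z\ge1$. Put $\theta(t)=\frac n\pi\arg(1+ty)$.
\begin{enumerate}
\item[(i)] If $t\le\frac12\Re z$, every sheaf with $\mu_{\min}>t$ lies in $\cP_y(>\theta(t))$.
\item[(ii)] Let $G\in\cP_y([-\epsilon_0,\epsilon_0])$. Then $\cH^j(G)=0$ for $j<0$, and $\cH^0(G)$ is torsion-free. For every point $o\in Y$,
\begin{multline*}
 u|\deg G|+\sum_{|I|\ge2}u^{|I|}|v_I(G)|+u^n\sum_{j\ne0}\dim\cH^j(G\otimes\OO_o)\\
 \le K\Bigl(B_y(G)+K|\Im N_y(G)|+Ku\exc(G)\Bigr).
\end{multline*}
\end{enumerate}
\end{theorem}

We prove the theorem at the end of the section. Until then $\tau$ is arbitrary, and the constants in the statements do not depend on it.

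\subsection{A family with $n$ parameters}
The next lemma is a form of the quadratic inequality of~\cite{YLiu}. The first step of its proof is the argument for the Bayer property in~\cite[Section~2]{Li}.

\begin{lemma}\label{lem:zerofree}
Let $E$ be semistable for a numerical stability condition with central charge $Z_z$, where $z\in\Hh^n$. Then $Z_z(E)$, regarded as an affine function of one variable $z_i$, has no zero in $\Hh$.
\end{lemma}

\begin{proof}
Let $D$ be a fiber of the $i$th projection. For any numerical stability condition $(Z,\cP)$ on $Y$, we claim that
\begin{equation}\label{eq:fiber}
 E\in\cP(\phi)\quad\Longrightarrow\quad E\otimes\OO_D\in\cP([\phi,\phi+1]).
\end{equation}
By (F1), each HN factor $A$ of $E\otimes\OO_D$ is supported on $D$, so $A(D)\simeq A$. Use the triangle $E\to E\otimes\OO_D\to E(-D)[1]$. It shows that the first factor has a nonzero map to $E$ or $E[1]$, and that the last receives one from $E$ or $E[1]$. This proves \eqref{eq:fiber}. In particular, $\Im\bigl(Z(E\otimes\OO_D)/Z(E)\bigr)\ge0$.

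The autoequivalences of $\Db(C)$ act on $\Db(Y)$ through the $i$th factor. They act on the rank and degree $(\rho,\delta)$ in that factor through all of $\mathrm{SL}_2(\Z)$. Tensoring by $\OO_D$ acts by $(\rho,\delta)\mapsto(0,\rho)$. Its conjugates are the maps $(\rho,\delta)\mapsto(d\rho-r\delta)(r,d)$, with $r,d$ coprime.

If $Z_z(E)$ depends on $z_i$, write it as $\beta(\zeta-z_i)$. Since $Z_z=\delta-2z_i\rho$, this corresponds to $(\rho,\delta)=(\beta/2,\beta\zeta)$. Apply the inequality above to the translates of our stability condition, and put $t=d/2r$. We get
\[
 \Im\frac{(t-\zeta)(t-z_i)}{\zeta-z_i}\ge0\qquad(t\in\Q).
\]
If $\zeta\in\Hh$, this says that $\Im\frac1{t-\zeta}\le\Im\frac1{t-z_i}$ for all real $t$. Both sides have integral $\pi$, so they are equal and $\zeta=z_i$. This contradicts $Z_z(E)\ne0$.
\end{proof}

\begin{lemma}\label{lem:family}
The conditions $\sigma_z$ extend to a continuous family over $\Hh^n$, with the following properties.
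\begin{enumerate}
\item[(1)] Along a path, $\pi\phi^\pm$ and the logarithm of the mass of any object change by at most $\int\sum|dz_i|/\Im z_i$. The same holds for $(N_y,\cP_y)$, with $y$ in place of $z$.
\item[(2)] Tensoring by $\OO(D)$, for a fiber $D$ of the $i$th projection, translates $z_i$ by $\frac12$.
\item[(3)] Exterior products of semistable sheaves on $C$ are semistable. The bundle $\OO(jh)$ has $\cP_y$-phase $\frac1\pi\sum\arg(1+(j-\tau)y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zerofree}, semistable objects satisfy $|\partial\log Z_z/\partial z_i|\le1/\Im z_i$. So Bridgeland's deformation theorem lets us move any $z_i$ by up to $\frac1{10}\Im z_i$. Finitely many such moves lead from a point as in (F2) to any point of $\Hh^n$. Uniqueness in (F1) shows that the result is well defined and continuous, and it gives~(2). The same derivative bound, applied to the stable factors of an object, gives~(1). The argument also applies to $N_y$, which has no zero with $y_i\in\Hh$.

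An exterior product of semistable sheaves is the image of a finite-length sheaf under an autoequivalence, so it is semistable by (F1). To find the phase of $\OO(jh)$, restrict it to a point through $n$ successive fibers. By \eqref{eq:fiber}, the charges determine the change of phase at each step.
\end{proof}

\begin{lemma}\label{lem:restriction}
Let $y=x+\ii u$ be diagonal, with $|x|\le\kappa u$ and $\Im z\ge1$. Let $o\in Y$ be any point and $C_i\subset Y$ a general translate of the $i$th factor. Let $L$ be a line bundle on $C$ with $|\deg L+2\tau|\le1$. With constants depending only on $n$ and $\kappa$,
\[
 \sum_j\dim\cH^j(E\otimes\OO_o)\lesssim\frac{M_y(E)}{u^n},\qquad
 \sum_j\rk\cH^j(E)\lesssim M_y(E),\qquad
 \sum_jh^j(C_i,E\otimes L)\lesssim\frac{M_y(E)}u .
\]
\end{lemma}

\begin{proof}
The numbers $|z-\tau|$, $\Im z$ and $d=\lfloor\Im z\rfloor$ are all comparable to $1/u$. The $\sigma_z$-mass $m$ is comparable to $u^{-n}M_y$. By Lemma~\ref{lem:family}, twisting by at most $d$ fibers of one projection multiplies $m$ by at most $2$. Tensoring by the structure sheaf of their union therefore multiplies $m$ by at most $3$.

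The mass of a complex with finite support is the total length of its cohomology. Restricting $E$ to one point, or to a grid of $d^n$ general points, gives the first two bounds.

Now restrict $E$ to a grid of $d^{n-1}$ curves parallel to the $i$th factor. The result is a direct sum of shifts of semistable sheaves $V$ on these curves. Each of them is $\sigma_z$-semistable, and
\[
 h^0(V\otimes L)+h^1(V\otimes L)\le|\chi(V\otimes L)|+2\rk V\lesssim|\chi(V)-2z\rk V|=m(V).
\]
So the third bound holds on one of these curves. By semicontinuity it holds on a general one.
\end{proof}

\subsection{A Harnack inequality}

\begin{lemma}\label{lem:concave}
Fix $E$ and all variables except $y_i$. Then $M_y(E)$ is a concave function of $(\Re y_i,|y_i|^2)$ on the convex set $\{(x,s):s>x^2\}$. For fixed $\Re y_i$, it is nondecreasing in $\Im y_i$.
\end{lemma}

\begin{proof}
Let $A_1,\ldots,A_l$ be the stable factors of $E$ at a given point. They remain stable nearby, so $M_y(E)\le\sum|N_y(A_j)|$ nearby, with equality at the point. Write $N_y(A_j)=\alpha+\beta y_i$. Lemma~\ref{lem:zerofree} says that $\Im(\alpha\bar\beta)\ge0$. Hence
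\[
 |\alpha+\beta y_i|^2=|\alpha|^2+2\Re(\alpha\bar\beta)\,x+|\beta|^2s+2\Im(\alpha\bar\beta)\sqrt{s-x^2}
\]
is concave, and so is its square root. A continuous function is concave if it is locally touched from above, at every point, by a concave function. Finally, a nonnegative concave function on a half-line is nondecreasing.
\end{proof}

Put $f_y(E)=M_y(E)-\Re N_y(E)\ge0$ and $b_i=-\Im\partial_iN_y(E)$. Thus $b_i$ is the derivative of $\Re N_y(E)$ with respect to $\Im y_i$, and it does not depend on $y_i$. Let $\Im y_i$ decrease to $0$, and use monotonicity of $M$ together with $M\ge\Re N$. This gives
\begin{equation}\label{eq:lower}
 f_y(E)+b_i\Im y_i\ge0\qquad(y\in\Hh^n).
\end{equation}

\begin{definition}
The \emph{defect} of $E$ at a diagonal point $y=x+\ii u$ is
\[
 \eta_y(E)=(n+1)f_y(E)+B_y(E)=f_y(E)+\sum_i\bigl(f_y(E)+ub_i\bigr).
\]
\end{definition}

By \eqref{eq:lower} we have $0\le f_y\le\eta_y$ and $ub_i\le\eta_y$. The defect of an object is the sum of the defects of its HN factors.

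\begin{proposition}\label{prop:harnack}
Let $y=x+\ii u$ be diagonal, $R\ge1$, and $\eta=\eta_y(E)$. Let $y'\in\C^n$ satisfy $|y_j'-x|\le Ru$ for all $j$. With constants depending only on $n$ and $R$,
\begin{equation}\label{eq:derivative}
 u\,\bigl|\partial_iN_{y'}(E)-\Re\partial_iN_y(E)\bigr|\lesssim\eta .
\end{equation}
If also $\Im y_j'\ge u/R$ for all $j$, then $f_{y'}(E)\lesssim\eta$.
\end{proposition}

\begin{proof}
The substitution $y_j\mapsto(y_j-x)/u$ preserves concavity, so we may assume that $y=\ii$. We use two elementary facts.

First, a nonnegative concave function on an open convex set is bounded, on each compact subset, by a constant times its value at a fixed point.

Second, let $b$ be the imaginary part of a multi-affine polynomial. Suppose that $b\le\eta$ at the center of a small polydisc and $b\gtrsim-\eta$ on the polydisc. Then $|b|\lesssim\eta$ on every bounded set. Indeed, the mean value property bounds the $L^1$-norm of $b$ on the polydisc, and all norms on this finite-dimensional space of functions are equivalent.

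We show by induction on $l$ that $f\lesssim\eta$ at the points $(y_1',\ldots,y_l',\ii,\ldots,\ii)$, uniformly on compact subsets of $\Hh^l$. The case $l=0$ is clear. Assume it for some $l<n$. By \eqref{eq:lower} and the second fact, $b=b_{l+1}$ satisfies $|b|\lesssim\eta$ at these points. Fix one of them, and let the next variable $\xi$ range over the half-disc $\{\xi\in\Hh:|\xi|<\rho\}$, with $\rho$ large. The function
\[
 g(\xi)=f+b\Im\xi+\rho|b|
\]
satisfies $g\ge f\ge0$. It differs from $M$ by an affine function of $\Re\xi$, so it is concave in $(\Re\xi,|\xi|^2)$. Since $g(\ii)\lesssim\eta$, the first fact completes the induction.

The case $l=n$ is the assertion about $f$. Applying \eqref{eq:lower} and the second fact once more, we get $|\Im\partial_iN|\lesssim\eta$ on bounded sets. A polynomial is determined by its imaginary part up to a real constant, so \eqref{eq:derivative} follows.
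\end{proof}

Since $N$ has real coefficients, $N_x(E)$ is real. Integrating \eqref{eq:derivative} from $x$ to $y$ gives
\begin{equation}\label{eq:K1}
 \Bigl|\Im N_y(E)-u\sum_i\Re\partial_iN_y(E)\Bigr|\le\kappa_0\,\eta_y(E),
\end{equation}
where $\kappa_0$ depends only on $n$, and in particular not on $x/u$. We fix such an integer $\kappa_0\ge3n$. If $|x|\le\kappa u$, then \eqref{eq:derivative} also applies around the origin. With constants depending on $n$ and $\kappa$, it gives
\begin{equation}\label{eq:coefficients}
 |\Im N_y(E)-u\deg E|\lesssim\eta_y(E),\qquad u^{|I|}|v_I(E)|\lesssim\eta_y(E)\quad(|I|\ge2).
\end{equation}

\subsection{Comparison with slope stability}
In this subsection $y=u(-\kappa+\ii)$, for any real $\kappa\ge\kappa_0$. Constants may depend on $n$ and $\kappa$. Put $\phi_0=\frac n\pi\operatorname{arccot}\kappa\le\frac18$. Skyscraper sheaves have phase $n-\phi_0$ at $y$, and phase $\phi_0$ at the reflected point $-\bar y$.

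\begin{lemma}\label{lem:cohomology}
Suppose that $\Im z\ge1$ and $E\in\cP_y([-\frac14,\frac14])$. Then $\cH^j(E\otimes\OO_o)=0$ for all $j<0$ and $o\in Y$. Hence $\cH^j(E)=0$ for $j<0$, and $\cH^0(E)$ is torsion-free. Moreover,
\[
 u^n\sum_{j>0}\dim\cH^j(E\otimes\OO_o)\lesssim\eta_y(E),\qquad
 \Im N_y(E)-u\deg\cH^0(E)\lesssim\eta_y(E).
\]
\end{lemma}

\begin{proof}
We have $\cH^j(E\otimes\OO_o)\simeq\Hom(\OO_o[-n-j],E)$. For $j<0$ this vanishes, because $\OO_o[-n-j]$ has phase at least $\frac78$. So $E$ is locally a complex of free modules in nonnegative degrees, which proves the first assertions.

Join $y$ to $-\bar y$ by diagonal points $y^{(0)},\ldots,y^{(l)}$ on a horizontal segment, with steps at most $u/2n$ and $l\lesssim1$. Each step moves phases by less than $\frac14$. Put $E_0=E$, and let $E_{a+1}$ be the part of $E_a$ with phases in $[-\frac14,\frac14]$ at $y^{(a+1)}$. The discarded HN factors have $\frac14<|\phi|\le\frac12$, so their total mass is at most $4f_{y^{(a+1)}}(E_a)$. By additivity of the defect and Proposition~\ref{prop:harnack},
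\[
 \eta_{y^{(a+1)}}(E_{a+1})\le\eta_{y^{(a+1)}}(E_a)\lesssim\eta_{y^{(a)}}(E_a).
\]
Thus $E$ is an iterated extension of $E_l$ and of objects of total $M_y$-mass $\lesssim\eta$, where $\eta=\eta_y(E)$.

Comparing phases at $-\bar y$ gives $\Hom(E_l,\OO_o[-j])=0$ for $j>0$. So $\cH^j(E_l)=0$ for $j>0$. Apply Lemma~\ref{lem:restriction} to the other pieces. This gives the first inequality, and also
\[
 \sum_{j>0}\rk\cH^j(E)\lesssim\eta,\qquad \sum_{j\ge2}h^j(C_i,E\otimes L)\lesssim\eta/u .
\]
Let $Q=\Cone(\cH^0(E)\to E)$. For general $C_i$, the group $H^j(C_i,Q\otimes L)$ vanishes for $j\le0$, and it equals $H^j(C_i,E\otimes L)$ for $j\ge2$. Therefore
\[
 2v_{\{i\}}(Q)+(\deg L+2\tau)\rk Q=\chi(C_i,Q\otimes L)\lesssim\eta/u .
\]
Since $u\le1$, we get $\deg Q\lesssim\eta/u$. The second inequality now follows from \eqref{eq:coefficients}.
\end{proof}

\begin{proposition}\label{prop:slope}
Every coherent sheaf $V$ with $\mu_{\min}(V)>\tau$ lies in $\cP_y(>0)$, for every $u>0$.
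\end{proposition}

\begin{proof}
\emph{Reduction to small $u$.} Let $E$ be stable of phase $\psi$, with $|\psi|\le\frac12$. Write $N=N_y(E)$ and $N'=\sum\partial_iN_y(E)$. Then $f_y(E)\le|\Im N|$. By \eqref{eq:K1} and $\kappa\ge\kappa_0$,
\[
 \Im(yN')=\kappa B_y+u\Re N'\ge\kappa\bigl(\eta_y-(n+1)f_y\bigr)+\Im N-\kappa_0\eta_y\gtrsim-|\psi|\,|N|.
\]
Lemma~\ref{lem:zerofree} gives $|yN'|\lesssim|N|$, so $\Im(yN'/N)\gtrsim-|\psi|$. Along the path $e^{-t}y$, the phase of $E$ therefore has derivative at most $K|\psi|$.

Apply this to the stable factors of an arbitrary object. Its largest phase $\phi^+(t)$ has upper right derivative at most $K\phi^+(t)$ whenever $0<\phi^+(t)\le\frac12$. By Gronwall's inequality, $\cP_y(\le0)\subset\cP_{e^{-t}y}(\le0)$ for $t\ge0$. Taking orthogonals gives $\cP_{e^{-t}y}(>0)\subset\cP_y(>0)$. So we may fix $V$ and let $u\to0$.

\smallskip\noindent\emph{The limit.} Choose a left resolution of $V$ by direct sums $W_a$ of bundles $\OO(jh)$ with $j\le\tau$. Let $S$ be the kernel of $W_0\to V$. Both $V$ and $S$ are direct summands of finite truncations of their resolutions. By Lemma~\ref{lem:family}(3), their phases are at least $-O(u)$.

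Suppose that the truncation $V\to Q$ of $V$ to phases $\le0$ is nonzero. Put $A=\Cone(W_0\to Q)[-1]$. It is an extension of $S$ and an object of $\cP_y(>0)$, and also an extension of $Q[-1]$ and $W_0$. So $A$ and $Q$ both have phases in $[-O(u),0]$. Their charges add up to $N_y(W_0)=O(1)$, so $f_y(A)+f_y(Q)=O(u^2)$. Since $B_y(W_0)=O(u^2)$, it follows that $\eta_y(A)+\eta_y(Q)=O(u^2)$.

By Lemma~\ref{lem:cohomology}, the image $J$ of $W_0\to\cH^0(Q)$ is a nonzero torsion-free quotient of $V$. The kernel of this map is $\cH^0(A)$. The same lemma gives
\[
 \Im N_y(Q)=\Im N_y(W_0)-\Im N_y(A)\ge u\deg J-O(u^2)\ge un\bigl(\mu_{\min}(V)-\tau\bigr)-O(u^2).
\]
This is positive for small $u$, which contradicts the phases of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Take $\kappa=2\kappa_0$. For $t\le\frac12\Re z$ we have $\Re(z-t)/\Im z\ge\kappa_0$, so Proposition~\ref{prop:slope} applies to $\sigma_z$ with $\tau=t$. Changing the normalization from $\tau=t$ to $\tau=0$ multiplies the charge by $(1+ty)^n$ and adds $\theta(t)$ to all phases. This proves~(i).

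For (ii), let $A\to G\to Q$ be the truncation at phase $0$, and put $\eta=\eta_y(G)\ge\eta_y(A)$. By Lemma~\ref{lem:cohomology}, $\cH^0(A)$ is a subsheaf of $\cH^0(G)$, and
\[
 \Im N_y(A)\le u\exc(G)+K'\eta,
\]
with $K'$ depending only on $n$. For $|\psi|\le\epsilon_0$ we have $1-\cos\pi\psi\le\pi\epsilon_0|\sin\pi\psi|$. Summing over the HN factors of $G$ gives
\[
 f_y(G)\le\pi\epsilon_0\bigl(2\Im N_y(A)-\Im N_y(G)\bigr)
 \le\pi\epsilon_0\bigl(2K'\eta+2u\exc(G)+|\Im N_y(G)|\bigr).
\]
Choose $\epsilon_0$ so that $2\pi(n+1)K'\epsilon_0\le\frac12$. Since $\eta=(n+1)f_y(G)+B_y(G)$, the term in $\eta$ can be absorbed, and
\[
 \eta\le2B_y(G)+K''\bigl(|\Im N_y(G)|+u\exc(G)\bigr).
\]
Now apply \eqref{eq:coefficients} and Lemma~\ref{lem:cohomology}.
\end{proof}

\section{Finite projections and Frobenius}\label{sec:projection}

From now on $\tau=0$, the integer $\kappa$ is that of Theorem~\ref{thm:model}, and $u$ is small and rational. Choose a finite map $\pi:X\to\Pj^n$ with $\pi^*\OO(1)=\OO(H)$. Compose it with a general automorphism of $\Pj^n$. Then $X'=X\times_{\Pj^n}Y$ is smooth by Kleiman's theorem, and connected by the Fulton--Hansen theorem. The projections $q':X'\to X$ and $\pi':X'\to Y$ are finite and flat. We polarize $X'$ by the pullback $\OO(1)$ of $H$. For a vector bundle $\cK$ on $X'$ put
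\[
 T_{\cK}(E)=\pi'_*(q'^*E\otimes\cK),\qquad T(E)=T_{\OO}(E)=q^*\pi_*E .
\]
These functors are exact on sheaves, and they send nonzero objects to nonzero objects.

Any finite collection of objects and maps is defined over a finitely generated subring $R\subset\C$. We reduce such data at geometric closed points of a sufficiently small dense open subset of $\operatorname{Spec}R$, of characteristic $p$. The phrases ``for $p\gg0$'' and ``as $p\to\infty$'' refer to these reductions. Writing $F$ for the absolute Frobenius and $E_p$ for the reduction of $E$, put
\[
 T_p(E)=T_{F_*\OO}(E_p)=F_*\pi'_*F^*q'^*E_p .
\]

\begin{theorem}\label{thm:existence}
For small $u$ there is a stability condition $\sigma=(Z,\cP)$ on $\Db(X)$, with the support property for $v$, and a number $\delta=O(u)$, such that the following hold.
\begin{enumerate}
\item[(i)] If $E\in\cP([a,b])$, then $T(E)$ has phases in $[a-11\delta,b+11\delta]$. So does $T_p(E)$ for $p\gg0$.
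\item[(ii)] If $T(E)$ has phases in $[a,b]$, then $E\in\cP([a-10\delta,b+10\delta])$.
\item[(iii)] If $T_p(E)\in\cP_y(\ge\phi)$ for $p\gg0$, then $E\in\cP(\ge\phi)$.
\end{enumerate}
\end{theorem}

Note that (iii) has no error term. We first compare $T$ with $T_p$.

\begin{lemma}\label{lem:twist}
There is a number $\delta=O(u)$, independent of $E$, $\cK$ and $p$, with the following properties. Tensoring by $q^*\pi_*\OO_X$ enlarges an interval of $\cP_y$-phases by at most $\delta$ on each side. If $T(E)$ has phases in $[a,b]$, then $T_p(E)$ has phases in $[a-\delta,b+\delta]$ for $p\gg0$. So does $T_{\cK}(E)$, for every numerically flat $\cK$.
\end{lemma}

\begin{proof}
Call a vector bundle \emph{$m$-bounded} if both it and its dual are direct summands of iterated extensions of objects $\OO(j)[l]$, with $|j|\le m$ and $l\ge0$. By Lemma~\ref{lem:family}, tensoring by $\OO(jh)$ moves phases by at most $n|j|/(\pi\Im z)=O(|j|u)$. Moreover $T_{\OO(j)}(E)=T(E)\otimes\OO(jh)$. Hence an $m$-bounded bundle enlarges intervals of phases by $O(mu)$. The fixed bundle $\pi_*\OO_X$ is $m$-bounded for some $m$, as one sees by truncating resolutions. By (F3) and (F4), the reductions of $T(E)$ have phases in $[a,b]$. It remains to find one $m$ for all the bundles $\cK$ in question.

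Resolve the diagonal of $X'$ on the left by direct sums of bundles $\OO(-a_l)\boxtimes\OO(-a_l)$. The structure sheaf of the diagonal is a direct summand of the truncation to $l\le2n$, and this remains true for $p\gg0$. So $\cK(e)$ is a summand of an iterated extension of the objects
\[
 R\Gamma(\cK(e-a_l))\otimes\OO(-a_l)[l],\qquad 0\le l\le2n .
\]
Fix $e$ such that $\OO(j)$ and $\OO(j)\otimes\omega_{X'}^{-1}$ are ample for all $j=e-a_l$. It suffices to know that $\cK(j)$ and $\cK^\vee(j)$ have no higher cohomology for these $j$. For numerically flat $\cK$ this is the Kodaira--Nakano vanishing theorem. For $\cK=F_*\OO$ we have $\cK^\vee=F_*\omega^{1-p}$. The groups in question are then the cohomology of $\OO(pj)$ and of $\omega\otimes(\OO(j)\otimes\omega^{-1})^p$. They vanish for $p\gg0$ by Serre's theorem over $R$.
\end{proof}

\begin{lemma}\label{lem:frobenius}
Let $E\in\Db(X)$, and let $V$ be a coherent sheaf on $X$.
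\begin{enumerate}
\item[(1)] As $p\to\infty$, we have $p^{-n}v_I(T_pE)\to|I|!\,v_{|I|}(E)$. Hence $p^{-n}N_y(T_pE)\to Z(E)$ and $p^{-n}B_y(T_pE)\to B(E)$.
\item[(2)] For a point $o\in Y$, with reduction $o_p$, we have $\dim\cH^j(T_pE\otimes\OO_{o_p})\ge p^n\dim\cH^j(TE\otimes\OO_o)$.
\item[(3)] We have $\liminf\mu_{\min}(T_pV)\ge\mu_{\min}(V)$. If $V$ is torsion-free, then $\limsup\mu_{\max}(T_pV)\le\mu_{\max}(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L=\OO(\sum t_ih_i)$. By Riemann--Roch,
\[
 \chi(T_pE\otimes L)=\chi\bigl(F^*(q'^*E_p\otimes\pi'^*L)\bigr)=p^n\int_Yq^*\pi_*(\ch E)\,e^{\sum t_ih_i}+O(p^{n-1}).
\]
Now use $q^*\pi_*(\ch_jE)=v_j(E)h^j$, and $\int h^j\prod_{i\notin I}h_i=2^nj!$ for $j=|I|$.

(2) The bundle $F_*\OO$ is free of rank $p^n$ on the finite scheme $\pi'^{-1}(o_p)$. The claim follows from base change and semicontinuity.

(3) We may assume that $V$ is torsion-free. Put $V'=q'^*V_p$. Slope semistability is open in families and is preserved by finite separable pullback. So $V'$ has the same extreme slopes as $V$. By \cite[Corollary~2.5]{Langer}, the extreme slopes of $F^*V'$ are $p\mu_{\max}(V)+O(1)$ and $p\mu_{\min}(V)+O(1)$.

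Let $Q$ be a slope-semistable sheaf on the reduction of $Y$. The tangent bundle of $Y$ is trivial, so the same result shows that $F^*Q$ is semistable. Hence $Q'=\pi'^*F^*Q$ is semistable of slope $p\mu(Q)$. By adjunction,
\[
 \Hom(Q,T_pV)=\Hom(Q',F^*V'),\qquad \Hom(T_pV,Q)=\Hom(F^*V',Q'\otimes\omega_{X'}).
\]
Take for $Q$ the first or the last slope HN factor of $T_pV$, compare slopes, and divide by $p$.
\end{proof}

\begin{lemma}\label{lem:sector}
Suppose that $E\ne0$ and that $T(E)$ has phases in $[a,b]$, where $b-a+2\delta\le\frac78$. Then $Z(E)$ is nonzero, its phase lies in $[a-\delta,b+\delta]$, and $\|v(E)\|\le K|Z(E)|$, with $K$ independent of $E$.
\end{lemma}

\begin{proof}
Here constants may depend on $u$, but not on $E$ or $p$. By Lemma~\ref{lem:twist}, $N_y(T_pE)$ lies in the stated sector, and $M_y(T_pE)\lesssim|N_y(T_pE)|$. On a fixed polydisc around $y$, Lemma~\ref{lem:family} gives $|N_{y'}|\le M_{y'}\lesssim M_y$. Hence $|v_I(T_pE)|\lesssim M_y(T_pE)$ for all $I$. Lemmas~\ref{lem:restriction} and~\ref{lem:frobenius}(2) give $p^n\lesssim M_y(T_pE)$. Divide by $p^n$ and pass to the limit.
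\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We modify Polishchuk's induction of t-structures~\cite[Theorem~2.1.2]{Polishchuk}, in the form given in~\cite[Lemma~5.1]{ALT}. In our situation the monad $\pi_*\pi^*$ may lower phases slightly.

Let $\cP'$ be the slicing of $\Db(\Pj^n)$ given by (F3), normalized like $\cP_y$. In the unbounded quasi-coherent derived categories of $\Pj^n$ and $X$, let $U_a$ and $\widehat V_a$ be the aisles generated by $\cP'(>a)$ and $\pi^*\cP'(>a)$~\cite[Theorem~A.1]{AJS}. The t-structure $U_a$ extends the one on $\Db(\Pj^n)$. By adjunction and Lemma~\ref{lem:twist},
\begin{equation}\label{eq:aisles}
 \widehat V_a^\perp=\pi_*^{-1}(U_a^\perp),\qquad \pi_*\widehat V_a\subset U_{a-\delta}.
\end{equation}

Let $E\in\Db(X)$, and let $A\to E\to Q$ be its truncation for $\widehat V_a$. We claim that $Q\in\Db(X)$. Choose $b\in(a,a+\frac12)$ with $e^{\ii\pi b}\in\R\cdot\Q(\ii)$. The charge on $\Pj^n$ takes values in $\Q(\ii)$, so the heart $\cB=\cP'((b-1,b])$ is noetherian~\cite[Proposition~5.0.1]{AP}. The heart of $U_{b-1}$ is $\operatorname{Ind}(\cB)$~\cite[Proposition~2.13]{AGH}, and $\cB$ is closed under quotients in it.

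For this t-structure, \eqref{eq:aisles} places $\pi_*A$ in degrees $\le0$ and $\pi_*Q$ in degrees $\ge0$. So $\pi_*Q$ and $\pi_*E$ have the same truncation to degrees $\ge1$, and $H^0(\pi_*Q)$ is a quotient of $H^0(\pi_*E)$. Thus $\pi_*Q\in\Db(\Pj^n)$. Since $\pi$ is finite, this proves the claim.

We obtain aisles $V_a=\widehat V_a\cap\Db(X)$. If $\pi_*E\in\cP'(>a)$, then $\pi_*Q$ lies in both $U_a$ and $U_a^\perp$, so $E\in V_a$. Together with \eqref{eq:aisles}, this shows that the t-structures are bounded and that
\[
 T^{-1}\cP_y((a,b])\subset\cQ(a,b]\subset T^{-1}\cP_y((a-\delta,b]).
\]
By Lemma~\ref{lem:sector}, we can apply Lemma~\ref{lem:straighten} with $\epsilon=3\delta$. This gives $\sigma$, and with Lemma~\ref{lem:twist} it gives (i) and~(ii).

For (iii), let $A\to E\to Q$ be the triangle in which $Q$ is the last HN factor of $E$. Suppose that its phase $\psi$ is less than $\phi$. By (i), $T_p(A)[1]$ has phases at least $\psi+\frac12$. So $T_p(Q)$ has phases at least $\min(\phi,\psi+\frac12)$, and at most $\psi+11\delta$. Since $T_p(Q)\ne0$, its phases lie in $[\phi,\psi+11\delta]$. By Lemma~\ref{lem:frobenius}(1), the phase of $Z(Q)$ lies in this interval too. This is a contradiction.
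\end{proof}

\section{The quotient by flat bundles}\label{sec:quotient}

The number $\theta(\frac12\Re z)$ is positive and depends only on $n$. On $[0,\frac12\Re z]$ the function $\theta$ is increasing, and $ut\lesssim\theta(t)$. Put
\[
 \epsilon_1=\tfrac12\min\bigl(\epsilon_0,\ \theta(\tfrac12\Re z)\bigr).
\]
Fix $u$ so small that Theorem~\ref{thm:existence} holds and $12\delta\le\epsilon_1$. Constants may now depend on $u$, but not on objects or on $p$.

\subsection{The inequality}

\begin{proposition}\label{prop:inequality}
Inequality \eqref{eq:main} holds. If $E\in\cP(0)$ and $w(E)=0$, then $E$ is a numerically flat bundle.
\end{proposition}

\begin{proof}
Let $E$ be semistable of phase $\psi$. If $\epsilon_1\le|\psi|\le\frac12$, the support property gives $\|w(E)\|+|B(E)|\lesssim|\Im Z(E)|$, which implies \eqref{eq:main}. So assume that $|\psi|\le\epsilon_1$.

By Theorem~\ref{thm:existence}(i), we can apply Theorem~\ref{thm:model}(ii) to $T(E)$ and to $T_p(E)$. In particular, $\cH^j(E)=0$ for $j<0$, and $\cH^0(E)$ is torsion-free. Define $t\ge0$ by $\theta(t)=\max(\psi,0)$. We claim that
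\begin{equation}\label{eq:mumax}
 \mu_{\max}(\cH^0(E))\le t .
\end{equation}
Otherwise there are a nonzero subsheaf $V\subset\cH^0(E)$ and a number $t'\le\frac12\Re z$ with $t<t'<\mu_{\min}(V)$. By Lemma~\ref{lem:frobenius}(3) and Theorem~\ref{thm:model}(i), the phases of $T_p(V)$ exceed $\theta(t')$ for $p\gg0$. Theorem~\ref{thm:existence}(iii) then gives $V\in\cP(\ge\theta(t'))$. Since $\theta(t')>\psi$, this contradicts $\Hom(V,E)\ne0$.

We have $\cH^0(T_pE)=T_p\cH^0(E)$ for $p\gg0$. By \eqref{eq:mumax} and Lemmas~\ref{lem:frobenius}(3) and~\ref{lem:restriction},
\[
 \exc(T_pE)\le n\bigl(t+o(1)\bigr)\rk\cH^0(T_pE)\lesssim\bigl(t+o(1)\bigr)\,|N_y(T_pE)| .
\]
Hence $\limsup p^{-n}\exc(T_pE)\lesssim t\,|Z(E)|\lesssim|\Im Z(E)|$. Apply Theorem~\ref{thm:model}(ii) to $T_p(E)$, divide by $p^n$, and let $p\to\infty$. By Lemma~\ref{lem:frobenius}, for every $o\in Y$,
\begin{equation}\label{eq:final}
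 \|w(E)\|+\sum_{j\ne0}\dim\cH^j(TE\otimes\OO_o)\lesssim B(E)+K|\Im Z(E)| .
\end{equation}
This proves \eqref{eq:main}.

Suppose that $\psi=0$ and $w(E)=0$. The right side of \eqref{eq:final} vanishes, so $T(E)$ is a vector bundle. Then $\pi_*E$ is a vector bundle. So $E$ is a maximal Cohen--Macaulay sheaf on a smooth variety, and hence a vector bundle too. It is slope-semistable by \eqref{eq:mumax}, and $v_1(E)=v_2(E)=0$. By \cite[Theorem~2]{Simpson}, it is an iterated extension of stable bundles with vanishing Chern classes. These are unitary flat by the Donaldson--Uhlenbeck--Yau theorem.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:existence} constructs $\sigma$. For $x\in X$, the sheaves $T(\OO_x)$ and $T_p(\OO_x)$ have finite length, so they are semistable of phase $\phi=\frac n\pi\arg y$. By parts (ii) and (iii) of that theorem, $\OO_x\in\cP([\phi,\phi+10\delta])$. Its charge has phase $\phi$, so it is semistable. This proves~(a).

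Proposition~\ref{prop:inequality} gives (b) and one direction of~(c). Conversely, let $V\ne0$ be numerically flat. Then $w(V)=0$, $Z(V)>0$, and $V$ is slope-semistable of slope $0$. For every $t<0$, the phases of $T_p(V)$ exceed $\theta(t)$ for $p\gg0$. Hence $V\in\cP(\ge0)$. By Lemma~\ref{lem:twist}, $T(V)=T_{q'^*V}(\OO_X)$ has phases in $[-2\delta,2\delta]$, so $V\in\cP(\le12\delta)$. Since $Z(V)$ is real, $V\in\cP(0)$.

For (d), use the torsion pair $\cT=\cP((\frac12,1])$, $\cF=\cP((0,\frac12])$ in $\cA$. Combine \eqref{eq:main} with the support property of $\sigma$. After changing $c$ and $K$, every $\sigma$-semistable $E$ of phase in $[-\frac12,\frac12]$ satisfies
\begin{equation}\label{eq:path}
 c\,\bigl(s\|v(E)\|+\|w(E)\|\bigr)\le\Re Z_s(E)+K|\Im Z_s(E)|\qquad(0\le s\le1).
\end{equation}
Sum this over the HN factors of an object of $\cF$ or of $\cT[-1]$. We obtain \eqref{eq:criterion} for $Z_s$, with class map $v$ when $s>0$ and with class map $w$ when $s=0$.

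For $s>0$, Lemma~\ref{lem:criterion} shows that $\sigma_s$ is a stability condition. For $s'$ near $s$, the deformation of $\sigma_s$ with charge $Z_{s'}$ assigns phases in $(-1,2]$ to the objects of $\cA$. It therefore equals $\sigma_{s'}$ by~\cite[Proposition~4.2(a)]{CP}. So the path is continuous.

For $s=0$, an object of $\cA$ with $w=0$ has $\Im Z=0$, so it lies in $\cP(1)$. By (c), the Serre subcategory $\cN$ of Lemma~\ref{lem:criterion} consists of the objects $V[1]$ with $V$ numerically flat. So $\Flat(X)$ consists of the objects whose $\cA$-cohomology lies in $\cN$. The quotient $\Db(X)/\Flat(X)$ then has a bounded t-structure with heart $\cA/\cN$~\cite[Proposition~2.20]{AGH}. By Lemma~\ref{lem:criterion}, $(Z_0,\cA/\cN)$ is a stability condition with the support property for~$w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
If $X$ is simply connected, then unitary flat bundles are trivial and $H^1(X,\OO_X)=0$. So every numerically flat bundle is trivial, and $\Flat(X)=\langle\OO_X\rangle$. If $\OO_X$ is also exceptional, the quotient functor restricts to an equivalence $\OO_X^\perp\simeq\Db(X)/\langle\OO_X\rangle$. Theorem~\ref{thm:main}(d) thus gives a stability condition on $\OO_X^\perp$, with central charge
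\[
 Z_0(E)=-u\Im P_E'(y)+\ii\Im P_E(y).
\]
It is numerical, because the numerical Grothendieck group of $\OO_X^\perp$ is a direct summand of that of $\Db(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conifold}]
Here $\cN$ consists of the objects $\OO_X^{\oplus r}[1]$, and it is a Serre subcategory of $\cA$. So $\OO_X[1]$ is simple in $\cA$, and hence $\sigma_s$-stable. Its mass is $sH^n$. By \eqref{eq:path}, the inequalities \eqref{eq:criterion} hold for $Z_s$ and $\|w\|$, with constants independent of $s$. The last step of the proof of Lemma~\ref{lem:criterion} then gives $c\|w(E)\|\le(K+3)|Z_s(E)|$ for every $\sigma_s$-semistable $E$. A stable object that is not a shift of $\OO_X$ has $w(E)\ne0$, and $w$ takes values in a lattice.
\end{proof}

\end{document}
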